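# The cone of flag vectors of Eulerian posets

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine, in every rank, all linear inequalities satisfied by the flag $f$-vectors of Eulerian posets. The closed cone of these vectors is rational polyhedral, and we give a finite recursion that produces generators. The cone equals that of doubled half-Eulerian posets, as Bayer and Hetyei conjectured. It has at least doubly exponentially many facets and extreme rays, and the description known through rank 7 fails in large rank. Almost every integral $\mathbf{cd}$-polynomial allowed by the inequalities is the $\mathbf{cd}$-index of an Eulerian poset.

## 1. Introduction

Let $P$ be a graded poset of rank $r=n+1\ge2$ with rank function $\rho$. For $S\subseteq[1,n]$, let $f_S(P)$ be the number of chains with rank set $S$. The *flag vector* is $f(P)=(f_S(P))_S$. The poset is *Eulerian* if $\mu(x,y)=(-1)^{\rho(y)-\rho(x)}$ for all $x\le y$.

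The *horizontal double* of $P$ replaces each element other than $\hat0,\hat1$ by two incomparable copies. It acts on flag vectors by the linear map $D(f)_S=2^{|S|}f_S$. A poset is *half-Eulerian* if its double is Eulerian. Equivalently, its Möbius function vanishes on all intervals of positive even length [BH2, §5].

Let $\mathcal G_r$, $\mathcal E_r$ and $\mathcal H_r$ be the closed convex cones generated by the flag vectors of graded, Eulerian and half-Eulerian posets of rank $r$.

### Previous results

Bayer and Billera [BB] found all linear *equations* on $\mathcal E_r$, the generalized Dehn–Sommerville equations. These are equivalent to the existence of the $\mathbf{cd}$-index [BK]. The problem of finding all linear *inequalities* was posed by Billera and Liu [BL]. It has been solved for a larger class and for a smaller one:

* Billera and Hetyei [BiH] showed that $\mathcal G_r$ is polyhedral, with a Catalan number (at most $4^r$) of extreme rays.
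* For Gorenstein\* posets, the inequalities say exactly that the $\mathbf{cd}$-index is nonnegative (Stanley [St], Karu [Ka]).

For Eulerian posets, Bayer [Ba1] determined which individual $\mathbf{cd}$-coefficients are always nonnegative. Bayer and Hetyei [BH1] found some facets and extreme rays in all ranks, and determined $\mathcal E_r$ for $r\le7$. They left three questions.

1. Is $\mathcal E_r=D\mathcal H_r$? This is conjectured in [BH1, §2].
2. Is $\mathcal E_r$ finitely generated [BH1, §4]?
3. Is $\mathcal H_r$ the intersection of $\mathcal G_r$ with the half-Eulerian Dehn–Sommerville subspace, as it is for $r\le7$ [BH2, §6]?

To my knowledge all three have remained open. See [Ba2] for a survey of the area.

### New results

**Theorem A.** For every $r$, $\mathcal E_r=D\mathcal H_r$.

**Theorem B.** For every $r$, the cone $\mathcal E_r$ is rational polyhedral. It is generated by the finitely many integer vectors $Df(U[v])$, $v\in U_r$, constructed in Section 3. Thus a homogeneous linear inequality holds for all Eulerian posets of rank $r$ if and only if it holds for these vectors.

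The *extension complexity* of a polyhedron is the least number of facets of a polyhedron that maps affinely onto it.

**Theorem C.** If $m\ge4$ and $r\ge12m+8$, then the extension complexity of $\mathcal E_r$ is at least $(3/2)^{2^{m-3}}$. The same lower bound holds for its numbers of facets and of extreme rays. In particular, Question 3 has a negative answer for all $r\ge164$.

**Theorem D.** Fix $r\ge3$. Consider the integral $\mathbf{cd}$-polynomials of degree $n$ and norm at most $t$ that lie in $\mathcal E_r$ and have $\mathbf c^n$-coefficient $1$. The proportion of them that are $\mathbf{cd}$-indices of Eulerian posets tends to $1$ as $t\to\infty$.

The generating set in Theorem B is large and redundant. By Theorem C, no linear description of singly exponential size exists, even with auxiliary variables.

Our starting point is the work of Ehrenborg, Hetyei and Readdy [EHR], who build posets as lifts of finite digraphs and express the Eulerian condition as a matrix identity. We replace posets by weighted digraphs with a distinguished family of paths (Section 2). These can all be reduced to one universal object (Section 3). They can also be lifted back to half-Eulerian posets (Section 4).

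## 2. Balanced networks

A *network* $M$ of rank $r$ consists of:

* a finite directed multigraph with vertex levels $V_0,\dots,V_r$ and edge sets $E_k$ from $V_{k-1}$ to $V_k$;
* a positive weight $w(e)$ on each edge;
* a family of directed paths, called *thin*, that contains every edge and is closed under taking subpaths.

Paths have positive length. The weight $w(\pi)$ of a path is the product of its edge weights. A path from $V_0$ to $V_r$ is *full*. Define $f_S(M)$ to be the total weight of the full paths that break into thin pieces when cut at the levels in $S$.

Put $\varepsilon(\pi)=\sum(-1)^k$, summed over all factorizations $\pi=\pi_1\cdots\pi_k$ into thin paths. Call $M$ *balanced* if
$$\sum_{\pi:u\to v}w(\pi)\varepsilon(\pi)=0\tag{1}$$
whenever the levels of $u$ and $v$ differ by a positive even number.

A thin path of length at least 2 has $\varepsilon=0$, and a non-thin path of length 2 has $\varepsilon=1$. So in a balanced network every path of length 2 is thin.

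Let $Z(u,u)=1$, and for $u\neq v$ let $Z(u,v)$ be the total weight of the thin paths from $u$ to $v$. Expanding $Z^{-1}=\sum_k(I-Z)^k$ shows that the left side of (1) is $Z^{-1}(u,v)$. Also
$$f_S(M)=\sum Z(v_0,v_1)Z(v_1,v_2)\cdots Z(v_{|S|},v_{|S|+1}),\tag{2}$$
summed over all sequences of vertices on the levels $\{0\}\cup S\cup\{r\}$.

The following operations preserve balance and multiply $f$ by a positive scalar:

* scaling all the weights in one $E_k$;
* merging all vertices of $V_0$, or all vertices of $V_r$;
* dividing the weight of an edge among parallel copies, with thinness inherited.

Disjoint union adds flag vectors. So the flag vectors of balanced networks of rank $r$ form a convex cone $\mathcal N_r$.

**Proposition 1.** If $P$ is Eulerian of rank $r$, then $f(P)\in D\mathcal N_r$.

*Proof.* Give each edge of the Hasse diagram weight $1/2$, and fix a total order on $P$. We use the chain selection of [BiH] and [BH2, §3]. Call a saturated chain $x_0\prec\dots\prec x_\ell$ thin if, for every $k\le\ell-2$, the element $x_{k+1}$ is one of the first two atoms of $[x_k,x_\ell]$.

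If one of the first two atoms of $[x,z]$ lies below $y\le z$, then it is one of the first two atoms of $[x,y]$. So subpaths of thin paths are thin.

Every interval of length at least 2 has at least two atoms. Hence an interval of length $\ell$ has exactly $2^{\ell-1}$ thin maximal chains, and $Z=(I+\zeta)/2$, where $\zeta$ is the zeta matrix of $P$. By (2), $f_S(M)=2^{-|S|-1}f_S(P)$.

Let $\Gamma=\operatorname{diag}((-1)^{\rho(x)})$. The Eulerian condition is $\Gamma\zeta\Gamma=\zeta^{-1}$. Therefore
$$\Gamma Z^{-1}\Gamma=2(I+\zeta^{-1})^{-1}=2I-Z^{-1},$$
which gives (1). ∎

## 3. The universal network

We construct balanced networks $U_{\le k}$ with integer weights and levels $U_0,\dots,U_k$. The level $U_0$ is a single vertex.

Suppose $U_{\le k-1}$ is given. A *stub* is a pair $s=(u,J)$, where $u\in U_{k-1}$ and $J$ is a possibly empty set of thin paths ending at $u$, closed under taking terminal subpaths. There are finitely many stubs.

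Let $a=(a_s)$ be a nonnegative vector indexed by the stubs. To *attach* $a$ means to add one new vertex at level $k$ and, for each $s=(u,J)$ with $a_s>0$, an edge $e$ of weight $a_s$ from $u$ to that vertex. The thin paths ending with $e$ are $e$ itself and the paths $\pi e$ with $\pi\in J$. Call the resulting rank $k$ network $U[a]$. Its flag vector is linear in $a$.

Balance of $U[a]$ is a system of homogeneous linear equations in $a$ with integer coefficients. The nonnegative solutions form a pointed rational polyhedral cone $A_k$. Define
$$U_k=\{\text{primitive integer vectors on the extreme rays of }A_k\},$$
and obtain $U_{\le k}$ by attaching all of these vectors.

For example, $U_1,U_2,U_3,U_4$ have $1,1,2,4$ elements. For $v\in U_4$, the $\mathbf{cd}$-indices of the vectors $Df(U[v])$ are $\mathbf c^3$, $2\mathbf{cd}$, $2\mathbf{dc}$ and $2\mathbf{cd}+2\mathbf{dc}$.

**Proposition 2.** The cone $\mathcal N_r$ is generated by the vectors $f(U[v])$, $v\in U_r$.

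*Proof.* These vectors lie in $\mathcal N_r$. Conversely, let $M$ be balanced. We show by induction on $k\le r-1$ that $M$ can be replaced by a balanced network with the same flag vector that agrees with $U_{\le k}$ on the levels up to $k$.

This suffices. For $k=r-1$, merge the top vertices, and then merge the top edges that have the same stub, adding their weights. The result is $U[a]$ for some $a\in A_r$, and $a$ is a nonnegative combination of $U_r$.

For $k=0$, merge $V_0$. Now let $1\le k\le r-1$, and suppose $M$ agrees with $U_{\le k-1}$. Each $e\in E_k$ has a stub, consisting of its initial vertex and the set of paths $\pi$ with $\pi e$ thin. For $x\in V_k$, let $a^x_s$ be the total weight of the edges into $x$ with stub $s$. Balance gives $a^x\in A_k$, so
$$a^x=\sum_{v\in U_k}\lambda_{xv}\,v,\qquad\lambda_{xv}\ge0.$$

A *table* $\tau$ at $x$ chooses, for each $s$ with $a^x_s>0$, an edge $\tau(s)$ into $x$ with stub $s$. Give it probability $\Pr(\tau)=\prod_s w(\tau(s))/a_s^x$.

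Define $M'$ to be $U_{\le k}$ on the levels up to $k$ and $M$ on the levels from $k+1$ on. Between these levels, take each old edge $g:x\to y$ in $E_{k+1}$, each $v$ with $\lambda_{xv}>0$, and each table $\tau$ at $x$. For each such choice add a *new edge*
$$(v,\tau,g):v\to y\quad\text{of weight}\quad\lambda_{xv}\Pr(\tau)\,w(g).$$

A path containing $(v,\tau,g)$ is *decoded* to a path of $M$ as follows. Replace $(v,\tau,g)$ by $g$. If there is a preceding edge, with stub $s$, replace it by $\tau(s)$. This is defined because $\lambda_{xv}v_s>0$ implies $a_s^x>0$. Declare the path thin if its decoding is thin.

The preceding edge and $\tau(s)$ have the same stub. So each subpath is thin exactly when the corresponding subpath of the decoding is thin. It follows that $M'$ is a network, and that decoding preserves $\varepsilon$ and the property of being counted by $f_S$.

Let $eg$ be an old path of length 2 through $x\in V_k$, where $e$ has stub $s$. The paths that decode to $eg$ have total weight
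$$\sum_v v_s\lambda_{xv}\cdot\Pr(\tau(s)=e)\cdot w(g)=w(e)w(g).$$
Hence $f(M')=f(M)$, and the sum (1) is unchanged for pairs of vertices on opposite sides of level $k$.

For a pair $(v,y)$ starting at level $k$, the sum (1) equals $\sum_x\lambda_{xv}Z_M^{-1}(x,y)$, which vanishes at even distance. Every other pair lies in $U_{\le k}$ or in the unchanged part of $M$. So $M'$ is balanced. ∎

## 4. From networks to posets

**Proposition 3.** If $M$ is a balanced network with rational weights, then $f(M)\in\mathcal H_r$.

We lift $M$ twice. Afterwards each thin path is the only path between its endpoints, while the endpoints of a non-thin path are joined by many paths. The result is the Hasse diagram of a poset that is nearly half-Eulerian, and we then correct its Möbius function.

### 4.1 Lifts

Choose a nonempty finite set of *states* $H_v$ for each vertex $v$, of the same size for all $v\in V_0$. For each edge $e:u\to v$ choose a rational row-stochastic $H_u\times H_v$ matrix $K_e$. Write $K_\pi$ for the product of these matrices along a path $\pi$.

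The *lift* has vertices $(v,h)$ with $h\in H_v$. Whenever $K_e(h,h')>0$, it has an edge $(u,h)\to(v,h')$ over $e$, of weight $w(e)K_e(h,h')$. A lifted path is thin if its projection is thin.

**Lemma 4.** Suppose $M$ is balanced and, for non-thin $\pi$, the matrix $K_\pi$ depends only on the endpoints of $\pi$. Then the lift is balanced, and its flag vector is a positive multiple of $f(M)$.

*Proof.* The claim about flag vectors follows from stochasticity. For the pair $(u,h),(v,h')$, the sum (1) equals $\sum_{\pi:u\to v}w(\pi)\varepsilon(\pi)K_\pi(h,h')$. Only non-thin paths contribute, and they all have the same factor $K_\pi(h,h')$. So the sum vanishes. ∎

### 4.2 Making thinness depend only on the endpoints

**Lemma 5.** Every network has a lift that satisfies the condition on $K_\pi$ in Lemma 4, and in which two paths with the same endpoints are either both thin or both non-thin.

*Proof.* The *slots* of level $k$ are the thin paths ending at level $k$, together with one extra symbol $*$. Let $s$ bound the number of slots on every level. Fix a set $\Omega$ of $(r+1)s$ *tokens*.

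A state at a vertex of level $k$ is a pair $(A,h)$. Here $A\subseteq\Omega$ has size $(k+1)s$, and $h$ is an injection from the slots of level $k$ into $A$. Let $K_e$ move $(A,h)$ to a uniformly random state $(A',h')$ of the next level subject to these conditions:

* $A\subset A'$;
* $h'(e)=h(*)$, and $h'(\sigma e)=h(\sigma)$ for each thin path $\sigma e$;
* every other slot receives a token of $A'\setminus A$.

Such states exist because $|A'\setminus A|=s$.

Consider a lifted path over $\pi$, from a state $(A,h)$ to a state $(A',h')$. By induction on its length, a slot at the final level holds a token of $A$ exactly when that slot is a thin path having $\pi$ as a terminal subpath. Such a slot exists if and only if $\pi$ is thin. So $\pi$ is thin if and only if the image of $h'$ meets $A$. This is a condition on the endpoints of the lifted path.

If $\pi$ is not thin, then $K_\pi((A,h),\cdot)$ is supported on the states $(A',h')$ with $A\subset A'$ and with the image of $h'$ disjoint from $A$. This distribution is invariant under the permutations of $\Omega\setminus A$, which act transitively on those states. It is therefore uniform, and independent of $\pi$. ∎

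### 4.3 Making thin paths unique

**Lemma 6.** Let $M$ be balanced with rational weights, and let $N\ge1$ be an integer. There is a balanced network with all weights $1$, whose flag vector is a positive multiple of $f(M)$, such that:

1. every thin path is the only path between its endpoints;
2. the endpoints of every non-thin path are joined by at least $N$ paths.

*Proof.* Apply Lemmas 4 and 5, scale the weights to integers, and replace each edge $e$ by $Nw(e)$ parallel copies of weight $1$. Call the result $M$ again. Its thinness depends only on endpoints. We lift it using nested one-time pads, a device from cryptography.

Let $X(v)$ be the set of vertices from which a non-thin path leads to $v$. For an edge $v\to v'$ we have $X(v)\subseteq X(v')$ and $v\notin X(v')$. Choose finite abelian groups $G_r,G_{r-1},\dots,G_0$, in that order, large enough that there are injective maps of sets
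$$\varphi_k:E_{k+1}\times G_{k+1}^{V_{k+1}}\longrightarrow G_k.$$

A state at $v\in V_k$ has one coordinate $h_u\in G_i$ for each $i\le k$ and each $u\in V_i\setminus X(v)$. The transition along an edge $e:v\to v'$ has three steps:

* choose $\xi\in G_{k+1}^{V_{k+1}}$ uniformly, and append it as the coordinates of level $k+1$;
* add $\varphi_k(e,\xi)$ to the coordinate $h_v$;
* erase the coordinates indexed by $X(v')$.

The new state records $\xi$. So the nonzero entries of $K_e$ depend only on $k$, and we may rescale all lifted weights to $1$.

*Balance.* Let $\pi$ be non-thin, with vertices $v_i,\dots,v_j$ and edges $e_{i+1},\dots,e_j$. Fix the initial state, and postpone all erasures to the end. Let $\xi_{i+1},\dots,\xi_j$ be the random choices.

For $i<k<j$, the final coordinates of level $k$ are $\xi_k$, with $\varphi_k(e_{k+1},\xi_{k+1})$ added in position $v_k$. Those of level $j$ are $\xi_j$. This is a triangular bijective change of variables, so the final coordinates of levels above $i$ are jointly uniform.

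Among the coordinates of level at most $i$, only $h_{v_i}$ changes. It is erased, because $v_i\in X(v_j)$. Thus $K_\pi$ depends only on $v_i$ and $v_j$, and Lemma 4 applies.

*Property 2.* There are at least $N$ non-thin paths with the same endpoints as $\pi$. They all have the same matrix $K_\pi$, so each has a lift with the same endpoints as any given lift of $\pi$.

*Property 1.* Suppose a thin path joins $(u,h)$ to $(v,h')$, with $u\in V_i$. Then every path from $u$ to $v$ is thin, so $u\notin X(v)$. On any lifted path between these states, $h'_u-h_u=\varphi_i(e,\xi)$, where $(e,\xi)$ describes the first step. So the endpoints determine the first step. The rest of the path is thin, and induction on the length finishes the proof. ∎

### 4.4 Correcting the Möbius function

Let $\nu(x,y)$ denote the number of maximal chains of an interval $[x,y]$.

For even $\ell\ge4$, let $Y_\ell$ be the following graded poset of rank $\ell$. It has two atoms and three coatoms, and each of the six atom–coatom pairs is joined by its own saturated chain. Each proper interval of $Y_\ell$ is a chain or has odd length $\ell-1$.

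The sum $\sum_{\hat0<t<\hat1}\mu(\hat0,t)$ equals $-2+3=1$ for $Y_\ell$. For a chain of length $\ell$ it equals $-1$.

**Lemma 7.** Let $Q$ be a graded poset of rank $r$ whose intervals of length 2 are chains. Suppose $|\mu(x,y)|\le\eta\,\nu(x,y)$ on all intervals of positive even length, where $6\eta\le1$. Then there is a half-Eulerian poset $Q^+$ of rank $r$ with
$$0\le f_S(Q^+)-f_S(Q)\le 6\eta\,2^r\nu(\hat0,\hat1)\quad\text{for all }S.$$

*Proof.* For each interval $[x,y]$ of $Q$ of even length $\ell\ge4$, glue in $|\mu(x,y)|$ new *pieces*, each with bottom $x$ and top $y$. Use copies of $Y_\ell$ if $\mu(x,y)>0$, and chains of length $\ell$ if $\mu(x,y)<0$. The transitive closure is a graded poset $Q^+$ that induces the original order on $Q$. Let $\mu^+$ be its Möbius function.

Let $t$ be an interior element of a piece glued at $(x,y)$. If $u<x$, then $x$ is comparable with every element of $[u,t]$, so $\mu^+(u,t)=0$. Every other interval with top $t$ is a proper interval of the piece. So $\mu^+$ vanishes on intervals of positive even length with a new top element. The same argument applies to a new bottom element.

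For $u\le y$ in $Q$, let $\gamma(u,y)$ be the sum of $\mu^+(u,t)$ over the interior elements $t$ of the pieces glued at $(u,y)$. By construction, $\gamma=\mu$ on intervals of positive even length. For $u\le v$ in $Q$, the previous paragraph gives
$$\delta_{uv}=\sum_{t\in[u,v]_{Q^+}}\mu^+(u,t)=\sum_{y\in[u,v]_Q}\bigl(\mu^+(u,y)+\gamma(u,y)\bigr).$$
Hence $\mu^++\gamma=\mu$ on $Q$, and $Q^+$ is half-Eulerian.

The pieces at $(x,y)$ have at most $6\eta\,\nu(x,y)$ maximal chains in total. Classify the new maximal chains of $Q^+$ by the set of ranks at which they lie in $Q$. There are fewer than $2^r$ classes. Since $6\eta\le1$, each class has at most $6\eta\,\nu(\hat0,\hat1)$ members. Distinct new chains with rank set $S$ extend to distinct new maximal chains, which gives the bound. ∎

*Proof of Proposition 3.* Assume $f(M)\ne0$, and let $M_N$ be the network given by Lemma 6. It has no parallel edges, so it is the Hasse diagram of its reachability order. For $u<v$, either the unique path from $u$ to $v$ is thin and $Z(u,v)=1$, or else $Z(u,v)=0$ and $\nu(u,v)\ge N$. In particular, intervals of length 2 are chains.

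Fix $x<y$ and a set of intermediate levels. Consider the chains from $x$ to $y$ on these levels that have a step $u<v$ with $Z(u,v)=0$. Each extends to at least $N$ maximal chains of $[x,y]$, so there are at most $\nu(x,y)/N$ of them. This has two consequences.

First, (2) gives
$$0\le\sum_{x\in V_0,\ y\in V_r,\ x<y}f_S([x,y])-f_S(M_N)\le f_{[1,n]}(M_N)/N.$$

Second, Philip Hall's formula for $\mu$ gives $|\mu(x,y)-Z^{-1}(x,y)|\le2^r\nu(x,y)/N$. Since $M_N$ is balanced, Lemma 7 applies with $\eta=2^r/N$ to every interval of length $r$, once $N$ is large.

Summing over these intervals,
$$\frac{\sum_{x,y}f([x,y]^+)}{f_{[1,n]}(M_N)}=\frac{f(M)}{f_{[1,n]}(M)}+O(4^r/N).$$
The left side lies in $\mathcal H_r$. Let $N\to\infty$. ∎

**Proof of Theorems A and B.** By Proposition 2, the cone $\mathcal N_r$ is generated by finitely many networks with integer weights. In particular it is closed. Propositions 1 and 3 now give
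$$\mathcal E_r\subseteq D\mathcal N_r\subseteq D\mathcal H_r\subseteq\mathcal E_r.$$
So all three cones are equal, and $\mathcal H_r=\mathcal N_r$. ∎

## 5. The lower bound

Fix $m\ge4$. Put $q=m-2$, $n=6m+3$ and $R=n+1$. We find a face of $\mathcal H_R$ that maps onto the cone over a cube of dimension $2^{m-3}$.

### 5.1 Patterns

A *pattern* $\mathcal I$ is an antichain of subintervals of $[1,n]$, called an interval system in [BiH]. For an interval $I$, put $t_I(\mathcal I)=1$ if $I$ contains no member of $\mathcal I$, and $t_I(\mathcal I)=0$ otherwise. Set $t_\emptyset=1$. Write $\mathcal I|_I$ for the set of members contained in $I$.

A *weighting* $\lambda$ gives each pattern a nonnegative mass. Its flag vector has $f_S$ equal to the mass of the patterns all of whose members meet $S$.

Call a function on patterns *visible* if it is a linear combination of products $t_{I_1}\cdots t_{I_k}$ in which the intervals are pairwise disjoint and non-adjacent. The $\lambda$-weighted sum of such a product is $f_S$, where $S$ is the complement of $\bigcup I_j$. So the $\lambda$-sum of a visible function is a linear function of the flag vector.

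A full path in a network of rank $R$ has a pattern. It consists of the minimal intervals $[a,b]$ for which the subpath from level $a-1$ to level $b+1$ is not thin. Thus a network gives a weighting with the same flag vector. By inclusion–exclusion, the value of $\varepsilon$ on the subpath from level $a-1$ to level $b+1$ is
$$\sum_{\mathcal J\subseteq\mathcal I,\ \bigcup\mathcal J=[a,b]}(-1)^{|\mathcal J|-1}.\tag{3}$$
Write $\varepsilon_a(\mathcal I)$ for this sum when $b=n$.

The part of a path up to level $a-1$ determines $\mathcal I|_{[1,a-2]}$. Since $R$ is even, the weighting of a balanced network therefore satisfies
$$\sum_{\mathcal I:\ \mathcal I|_{[1,a-2]}=\mathcal L}\lambda(\mathcal I)\,\varepsilon_a(\mathcal I)=0\qquad\text{for all odd $a$ and all }\mathcal L.\tag{4}$$

**Lemma 8.** Suppose $\lambda$ satisfies (4). Suppose also that, in the patterns of its support, every member not containing $n$ has an odd left end and an even right end. Then the flag vector of $\lambda$ lies in $\mathcal H_R$.

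*Proof.* For $k\le n$, take as vertices of level $k$ the restrictions to $[1,k-1]$ of the patterns in the support. For $k\ge1$, join each vertex to its restriction on the previous level by an edge of weight 1. For each $\mathcal I$ in the support, add an edge of weight $\lambda(\mathcal I)$ from $\mathcal I|_{[1,n-1]}$ to a single top vertex.

Declare a path from level $i$ to level $j$ thin if the pattern recorded by its last edge has no member inside $[i+1,j-1]$. This network has weighting $\lambda$. Balance at the top vertex is (4). Balance elsewhere follows from (3), since no interval of odd size in $[1,n-1]$ is a union of members. Finally, $\mathcal N_R=\mathcal H_R$. ∎

### 5.2 Standard patterns

For $1\le i\le m$ and $c\in\{0,1,2\}$, put $J(i,c)=[6i-5+2c,\,6i]$. Identify a word $u=u_1\cdots u_p$ over $\{0,1,2\}$ with the pattern $\{J(i,u_i):i\le p\}$. Let $\theta(u)=1$ if $u$ has an odd number of zeros, and $\theta(u)=-1$ otherwise.

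Let either $p<m$ and $c\in\{1,2\}$, or $p=m$ and $c=0$. With $a=6p+1+2c$, define
$$\langle u,c\rangle=\begin{cases}u\cup\{[a,n]\}&\text{if }\theta(u)=1,\\ u\cup\{[a,a+1],\,[a+1,n]\}&\text{if }\theta(u)=-1.\end{cases}$$
Then $\varepsilon_a(\langle u,c\rangle)=\theta(u)$. These patterns, together with $\{[1,n]\}$, are called *standard*.

The *type* of a nonempty pattern $\mathcal I$ is the pair $(T,\mathcal I|_{[1,T-2]})$, where $T$ is the left end of its last member. For a standard pattern the second component is a word, which we call the word of the type. The possibilities are:

| $T$ | length of the word |
|---|---|
| $1$ | $0$ |
| $6p+3,\dots,6p+6$, with $0\le p<m$ | $p$ |
| $6m+1$ | $m-1$ |
| $6m+2$ | $m$ |

A standard pattern is determined by its type unless $T=6m+1$.

**Lemma 9.** Let $\lambda$ and $\lambda'$ have the same flag vector, with $\lambda'$ supported on standard patterns.

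1. They give the same mass to each type. On their supports, the indicator of each type agrees with a fixed visible function.
2. Every pattern in the support of $\lambda$ has the same members with left end at most $6q$ as the standard patterns of its type.

*Proof.* (1) The empty pattern has mass $f_\emptyset=0$. The function $t_{[T+1,n]}-t_{[T,n]}$ indicates that the last member starts at $T$. Its product with any visible function of $\mathcal I|_{[1,T-2]}$ is visible. So for fixed $T$, the weightings that $\lambda$ and $\lambda'$ induce on $[1,T-2]$ have the same flag vector.

The second induced weighting is supported on words of a single length $p$. The following nonnegative visible functions vanish on those words, and hence on the support of the first:

* $t_{J(i,0)}$ for $i\le p$;
* $t_{[a,b-1]}-t_{[a,b]}$ for $b\notin\{6,12,\dots,6p\}$;
* $t_{[a+1,b]}-t_{[a,b]}$ for even $a$.

Thus each block $J(i,0)$ with $i\le p$ contains a member, every member ends at the end of such a block, and every member has an odd left end. So the first induced weighting is also supported on words of length $p$.

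On these words, the indicator of $u$ is a visible function $\chi_u$. It is the product over $i$ of $t_{J(i,1)}$, $t_{J(i,2)}-t_{J(i,1)}$ or $1-t_{J(i,2)}$, according as $u_i$ is $0$, $1$ or $2$. The required indicator of the type is $\chi_u\,(t_{[T+1,n]}-t_{[T,n]})$.

(2) First let $|u|=p\le q$, $\theta(u)=-1$, $c\in\{1,2\}$ and $a=6p+1+2c$. We claim that every pattern in the support of $\lambda$ with the type of $\langle u,c\rangle$ has a member inside $[a,a+1]$.

Consider the visible function $g=\chi_u\,(1-t_{[a,a+1]})$ on the two supports. It vanishes when $T<a$, and it depends only on the type when $T\ge a+3$. If $g\ne0$ and $a\le T\le a+2$, then the word of the type begins with $u$. The table and $\theta(u)=-1$ then force the type to be that of $\langle u,c\rangle$.

By (1), the $\lambda$-sum and the $\lambda'$-sum of $g$ over this one type agree. The latter is the full mass of the type. So $g=1$ on all patterns of this type in the support of $\lambda$, which proves the claim.

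Now let $\mathcal I$ be in the support of $\lambda$, and let $\mathcal I'$ be standard of the same type. Let $I$ be an interval with left end at most $6q+1$.

* If $T\le6q+6$, then by the claim every member of $\mathcal I'$ contains a member of $\mathcal I$. So $t_I(\mathcal I)\le t_I(\mathcal I')$.
* If $T>6q+6$, the word has length at least $q+1$. Either $I\subseteq[1,6q+6]$ or $I\supseteq J(q+1,0)$. In both cases $t_I$ depends only on the type.

The $\lambda$-sum and the $\lambda'$-sum of $t_I$ agree, so $t_I(\mathcal I)=t_I(\mathcal I')$ in all cases. These values determine the members with left end at most $6q$. ∎

### 5.3 A cube of exponential dimension

Let $W=\{0,1\}^{q-1}$, a set of words of size $d=2^{m-3}$.

**Proposition 10.** Some face of $\mathcal H_R$ maps linearly onto the cone over $[0,1]^W$.

*Proof.* **The vertices.** Fix $b\in\{1,2\}^W$. Put $c(u)=b_u$ for $u\in W$, $c(u)=0$ for $|u|=m$, and $c(u)=1$ otherwise. Grow a binary tree of words from the empty word, giving each $u$ of length less than $m$ the children $u0$ and $u\,c(u)$. Let $\lambda_b$ give mass 1 to $\{[1,n]\}$ and to $\langle u,c(u)\rangle$ for each $u$ in the tree.

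The nonzero terms of (4) for $\lambda_b$ occur in the following pairs:

* For $a=1$: the patterns $\{[1,n]\}$ and $\langle0^m,0\rangle$.
* For $a=6p+1$ with $1\le p\le m$, and $\mathcal L=u$ of length $p-1$: the patterns $\langle u\,0\,0^{m-p},0\rangle$ and $\langle u\,c(u)\,0^{m-p},0\rangle$.
* For $\mathcal L=u$ of length $p<m$, and $a=6p+1+2c(u)$: the patterns $\langle u,c(u)\rangle$ and $\langle u\,c(u)\,0^{m-p-1},0\rangle$.

The list is complete because a pattern $\langle u,c\rangle$ with $|u|<m$ leaves the position $6|u|+1$ uncovered. By (3) and the definition of $\theta$, the two terms in each pair cancel. So by Lemma 8, the flag vector $f^b$ of $\lambda_b$ lies in $\mathcal H_R$.

**The face.** Let $F$ be the smallest face of $\mathcal H_R$ containing all the $f^b$, and let $f\in F$. There is $f'\in\mathcal H_R$ such that $f+f'$ is a positive multiple of $\sum_bf^b$. Choose balanced networks with flag vectors $f$ and $f'$, and let $\lambda$ be the weighting of the first. Lemma 9, applied to the sum of the two weightings, describes the support of $\lambda$.

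For $u\in W$ and $c\in\{1,2\}$, put $x_{u,c}=\lambda(\langle u,c\rangle)\ge0$. This pattern has $T\le6q$, so by Lemma 9(2) no other pattern of its type is in the support. By Lemma 9(1), $x_{u,c}$ is a linear function of $f\in F$. At $f^b$ it equals 1 if $b_u=c$, and 0 otherwise.

For $1\le|u|\le q$, let $\sigma(u)$ be the sum of $\lambda(\mathcal I)\,\varepsilon_{6|u|+1}(\mathcal I)$ over the patterns whose type has a word beginning with $u$. We claim:
$$\sigma(u0)+\sigma(u1)+\sigma(u2)=0\qquad(0\le|u|\le q-1),\tag{5}$$
$$\sigma(u)=-\sigma(u0)\qquad(1\le|u|\le q-1),\tag{6}$$
$$\sigma(uc)=\theta(u)\,x_{u,c}\qquad(u\in W,\ c=1,2).\tag{7}$$
Put $p=|u|$, and note that $\varepsilon_a(\mathcal I)\ne0$ requires a member starting at $a$.

* Equation (5) is (4) with $a=6p+7$ and $\mathcal L=u$. Indeed, a contributing pattern has $T\ge6p+7$, so its word has length at least $p+1$.
* For (6), Lemma 9(2) shows that a member starting at $6p+1$ must be $J(p+1,0)$, and that no other member then starts in that block. So $\varepsilon_{6p+1}=-\varepsilon_{6p+7}$ by (3).
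* Equation (7) is (4) with $a=6p+1+2c$ and $\mathcal L=u$. By Lemma 9(2), a contributing pattern is either $\langle u,c\rangle$ or has a word beginning with $uc$. In the second case $\varepsilon_a=-\varepsilon_{6q+1}$.

By Lemma 9(1), the letter 2 does not occur among the first $q-1$ letters of any word in the support. So (5) and (6) show that $\theta(u)\sigma(u)$ has one common value $z$ on all nonempty words over $\{0,1\}$ of length at most $q-1$. For $u\in W$, equations (5)–(7) give
$$x_{u,1}+x_{u,2}=-\theta(u)\sigma(u0)=\theta(u)\sigma(u)=z.$$
Thus $f\mapsto(z,(x_{u,1})_{u\in W})$ maps $F$ into the cone over the cube. The vectors $f^b$ map to all of its generators. ∎

**Proof of Theorem C.** Let $r\ge2R$. Write $\mathcal H_R\otimes\mathcal H_R$ for the polyhedral cone generated by the tensors $f\otimes f'$ with $f,f'\in\mathcal H_R$. Define
$$\Delta(f)_{S,S'}=f_{S\,\cup\,\{R\}\,\cup\,(R+S')\,\cup\,[2R,\,r-1]}\qquad(S,S'\subseteq[1,R-1]).$$

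If $Q$ is half-Eulerian of rank $r$, then $\Delta f(Q)$ is a sum of tensors $f([\hat0,x])\otimes f([x,y])$ with $\rho(x)=R$ and $\rho(y)=2R$.

Conversely, stack half-Eulerian posets $Q_1,Q_2$ of rank $R$ and a chain of length $r-2R$, identifying each top with the next bottom. The result is half-Eulerian, because $\mu$ vanishes on intervals with a gluing point in their interior. Its flag vector maps to $f(Q_1)\otimes f(Q_2)$. Both cones being polyhedral, $\Delta\mathcal H_r=\mathcal H_R\otimes\mathcal H_R$.

Let $\phi$ be a nonnegative functional on $\mathcal H_R$ that vanishes exactly on $F$, and let $\psi$ be positive on $\mathcal H_R\setminus\{0\}$. Then $\phi\otimes\psi+\psi\otimes\phi$ exposes $F\otimes F$ as a face. By Proposition 10, this face maps onto the cone generated by the tensors $(1,x)\otimes(1,y)$ with $x,y\in\{0,1\}^d$.

The functional $\sum_i(x_i+y_i-2x_iy_i)$ exposes the face where $x=y$. That face is the cone over the correlation polytope $\operatorname{conv}\{xx^{T}:x\in\{0,1\}^d\}$. This polytope has extension complexity at least $(3/2)^d$, by Kaibel and Weltge [KW], who sharpened [FMPTW].

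Extension complexity does not increase under linear images or under intersection with affine subspaces. So the same bound holds for $\mathcal H_r$ and for $\mathcal E_r=D\mathcal H_r$. The extension complexity of a pointed cone is at most its number of facets, and at most its number of extreme rays.

Finally, any intersection of $\mathcal G_r$ with a subspace has extension complexity at most $4^r$, by [BiH]. For $r\ge164$ and $m=\lfloor(r-8)/12\rfloor\ge13$, this is less than $(3/2)^{2^{m-3}}$. ∎

The least rank at which Question 3 has a negative answer therefore lies between 8 and 164. We have not determined it.

## 6. Proof of Theorem D

Again let $n=r-1$. Identify flag vectors with $\mathbf{cd}$-indices, so that $f_\emptyset$ is the coefficient of $\mathbf c^n$. Eulerian posets have integral $\mathbf{cd}$-indices [BK]. Let $\Lambda$ be the lattice of integral $\mathbf{cd}$-polynomials of degree $n$ with no $\mathbf c^n$ term.

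Given Eulerian posets $P,P'$ of rank $r$, form $P\#P'$ by identifying their bottoms and identifying their tops. If $r$ is even, also glue in the horizontal double of $Y_r$ in the same way. All proper intervals of $P\#P'$ are Eulerian.

The sum $\sum_{\hat0<x<\hat1}(-1)^{\rho(x)-1}$ is additive under this gluing. It equals $0+0=0$ for odd $r$, and $2+2-2=2$ for even $r$. So $P\#P'$ is Eulerian.

We have $f(P\#P')=f(P)+f(P')+g$ for a fixed vector $g$. Hence
$$\Sigma=\{f(P)+g:\ P\text{ Eulerian of rank }r\}$$
is a subsemigroup of $\Lambda$.

The polynomials $\mathbf c$ and $\mathbf c^2+\mathbf d$ are $\mathbf{cd}$-indices of Boolean lattices. The join of Eulerian posets is Eulerian and multiplies $\mathbf{cd}$-indices [St]. Differences of the degree $n$ products of these two polynomials generate $\Lambda$. So $\Sigma$ generates $\Lambda$ as a group.

Let $K=\mathcal E_r\cap\{f_\emptyset=0\}$. If $s\in\Sigma$, then $ks-g\in\mathcal E_r$ for all $k\ge1$, so $s\in K$. Conversely, each point of $K$ is a limit of nonnegative combinations $\sum\alpha_if(P_i)$ with $\sum\alpha_i\to0$. It is then also the limit of $\sum\alpha_i(f(P_i)+g)$. Thus $K$ is the closed cone generated by $\Sigma$.

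Let $B$ be the unit ball of $\Lambda\otimes\mathbb R$, with volume normalized by $\Lambda$. Choose a finite subset of $\Sigma$ that generates the group $\Lambda$, and whose cone $K'$ has $\operatorname{vol}(K'\cap B)$ as close as desired to $\operatorname{vol}(K\cap B)$.

A finitely generated semigroup with group $\Lambda$ contains all points of $\Lambda$ in some translate of its cone [Kh]. So at least $(\operatorname{vol}(K'\cap B)+o(1))\,t^{\operatorname{rank}\Lambda}$ polynomials of norm at most $t$ are $\mathbf{cd}$-indices of Eulerian posets.

By Theorem B, $\mathcal E_r\cap\{f_\emptyset=1\}$ is a polyhedron with recession cone $K$. It therefore contains $(\operatorname{vol}(K\cap B)+o(1))\,t^{\operatorname{rank}\Lambda}$ integral points of norm at most $t$. Comparing the two counts proves the theorem. ∎
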